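# Log-correlated Gaussian fields conditioned on large level sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact asymptotics of the probability that an intermediate level set of a log-correlated Gaussian field is larger than usual by a power of the system size. The result holds in every dimension, under assumptions on the covariance alone. For the two-dimensional discrete Gaussian free field it sharpens a theorem of Aïdékon, Hu and Shi and answers a question of Chen and Ma, with an explicit constant. Conditioned on this event, the level set condenses in one mesoscopic region. We identify the joint limit of its size, position, scale and shape. In the plane, the shape is the unit-area Liouville quantum sphere.

## 1. Introduction

Let $h$ be a centered Gaussian field on a lattice domain $D_N\subset\mathbb Z^d$ with diameter of order $N$, whose covariance in the bulk is $\log(N/|x-y|)$ up to bounded terms. The main example is the two-dimensional discrete Gaussian free field (DGFF). Put $n=\log N$ and, for $\alpha>0$, consider the level set
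$$\mathcal H_N=\{x\in D_N: h(x)\ge \alpha n\}.$$

For the DGFF and $\alpha<2$, the typical behavior is known. Daviaud [D06] showed that $\#\mathcal H_N=N^{2-\alpha^2/2+o(1)}$. Biskup and Louidor [BL19] showed that the counting measure of $\mathcal H_N$, divided by $N^{2-\alpha^2/2}/\sqrt n$, converges to a Liouville quantum gravity measure with parameter $\alpha$.

Much less is known about atypical behavior. Aïdékon, Hu and Shi [AHS19] proved that for $2-\alpha^2/2<a<2$,
$$\mathbb P(\#\mathcal H_N\ge N^a)=N^{-I+o(1)},\qquad I=\frac{\alpha^2}{2-a}-2,$$
together with an analogue for branching Brownian motion (BBM). Chen and Ma [CM24] found the exact asymptotics for BBM and described the overlap and the maximum of the conditioned process. Their proof uses the branching structure, and they left the DGFF open. We address two questions.

> **Question 1.** What is hidden in the factor $N^{o(1)}$, and how does it depend on the field?
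>
> **Question 2.** What does a level set of this abnormal size look like?

### 1.1. Main results

Let $D\subset\mathbb R^d$ be bounded and open, with $\partial D$ of zero Lebesgue measure. For compact $K$, write $K_N=\mathbb Z^d\cap NK$. Let $D_N\subset \mathbb Z^d\cap ND$ contain $K_N$ for every compact $K\subset D$ and all large $N$. Write $|x|_+=|x|\vee1$, and let $G_N$ be the covariance of $h$. We make three assumptions.

**(A1)** We have $-C\le G_N(x,y)\le\log(N/|x-y|_+)+C$ on $D_N\times D_N$. For each compact $K\subset D$, we have $G_N(x,y)\ge\log(N/|x-y|_+)-C_K$ on $K_N\times K_N$.

**(A2)** There are continuous $f,v:D\to\mathbb R$ such that, whenever $x/N$ and $y/N$ tend to the same $u\in D$ and $|x-y|\to\infty$,
$$G_N(x,x)-\log N\to v(u),\qquad G_N(x,y)-\log\frac N{|x-y|}\to f(u).$$

**(A3)** There is a field $h^+$ satisfying (A1) in an open set $D^+\supset\overline D$ such that $h^+=h+\Phi$ on $D_N$, with $\Phi$ a centered Gaussian field independent of $h$.

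Assumption (A3) only serves to control the boundary. All three assumptions hold for the DGFF (Appendix B). They also hold, with $\Phi=0$, for any field with covariance $-\log|u-u'|$ plus a continuous function on a neighborhood of $\overline D$, mollified and sampled at scale $1/N$.

Throughout, $\alpha>0$ and $(d-\alpha^2/2)_+<a<d$. Define
$$\gamma=\frac{2(d-a)}\alpha,\quad \kappa=\frac{2d}{\gamma^2},\quad b=\frac{2d}\gamma,\quad \nu=\frac{b-\gamma}2,\quad p=\frac{\alpha-\gamma}{b-\gamma},\quad I=\frac{d\alpha^2}{2(d-a)}-d .$$
Then $\gamma\in(0,\sqrt{2d})$, $\kappa>1$ and $p\in(0,1)$. We also set
$$\sigma^2=\frac{1-p}{1-p+\kappa p},\qquad \omega(u)=e^{d(\kappa-1)f(u)+d\,v(u)} .$$
By (A1), $\omega$ is bounded.

We now define the limiting shape. Let $\varrho$ be the uniform probability measure on the unit sphere if $d\ge2$, and on $[-1,1]$ if $d=1$. Put $U(w)=\int\log|w-w'|\,\varrho(dw')$ and $U_0=\int U\,d\varrho$. Let $X$ be the centered Gaussian field on $\mathbb R^d$ with covariance
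$$G_X(w,w')=-\log|w-w'|+U(w)+U(w')-U_0,$$
and let $\mathsf M_X=e^{\gamma X-\gamma^2\mathbb EX^2/2}dw$ be its multiplicative chaos. For a unit vector $\theta$, define
$$\mathsf m_\theta(dw)=\frac{e^{(3\gamma^2-2d)U(w)}}{|w|^{\gamma^2}|w-\theta|^{\gamma^2}}\,\mathsf M_X(dw).$$
We will see that its total mass $|\mathsf m_\theta|$ has a finite moment of order $\kappa-2$. Set
$$\mathsf T_{\gamma,d}=\frac{|B(0,1)|}{\kappa-1}\,e^{\gamma^2(\kappa-2)(\kappa-3)U_0/2}\,\mathbb E\big[|\mathsf m_\theta|^{\kappa-2}\big].$$
Let $\mathsf S_{\gamma,d}$ be the law of $(\theta,\mathsf m_\theta/|\mathsf m_\theta|)$, where $\theta$ is uniform and independent of $X$, after biasing by $|\mathsf m_\theta|^{\kappa-2}$.

Finally, fix $\lambda_N>0$ with $\log\lambda_N=o(\sqrt n)$, and let
$$\mathcal E_N=\{\#\mathcal H_N\ge\lambda_NN^a/\sqrt n\}.$$

**Theorem 1.1 (Precise large deviations).** *Under (A1)–(A3), as $N\to\infty$,*
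$$\mathbb P(\mathcal E_N)\sim C_\star\,\lambda_N^{-\kappa}N^{-I},\qquad C_\star=\frac{\sigma\,\mathsf T_{\gamma,d}}{\big(\gamma\sqrt{2\pi(1-p)}\big)^{\kappa}}\int_D\omega(u)\,du .$$

In the plane the constant can be computed. Let $D\subset\mathbb R^2$ be simply connected, and let $D_N=\{x:\operatorname{dist}_\infty(x/N,D^c)>1/N\}$. For the unit square one may also take $D_N=\{1,\dots,N-1\}^2$. We normalize the DGFF so that $G_N$ is $\pi/2$ times the Green function of simple random walk killed outside $D_N$.

**Corollary 1.2 (The DGFF).** *For the DGFF,*
$$\mathbb P(\#\mathcal H_N\ge N^a)\sim C_\star\,(\log N)^{-2/\gamma^2}N^{-I},$$
*where*
$$C_\star=\frac{8e^{2\gamma_E}\sigma}{\pi\,\Gamma(\kappa)}\left(\frac{\sqrt\pi\;\Gamma(1/\kappa)}{\gamma\sqrt{2(1-p)}\;\Gamma(1-1/\kappa)}\right)^{\kappa}\int_D\operatorname{CR}(u,D)^{2\kappa}\,du .$$
*Here $\gamma_E$ is Euler's constant and $\operatorname{CR}$ is the conformal radius.*

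The next two theorems answer Question 2. Given $h$, let $\mathsf x,\mathsf x'$ be independent uniform points of $\mathcal H_N$. Put $\mathsf r=|\mathsf x-\mathsf x'|_+$, and let $\Pi_N$ be the uniform probability measure on $(\mathcal H_N-\mathsf x)/\mathsf r$.

**Theorem 1.3 (Condensation).** *Under (A1)–(A3), conditionally on $\mathcal E_N$,*
$$\left(\frac{\sqrt n\,\#\mathcal H_N}{\lambda_NN^a},\ \frac{\mathsf x}N,\ \frac{\nu\,(\log(N/\mathsf r)-pn)}{\sqrt{pn}},\ \Big(\frac{\mathsf x'-\mathsf x}{\mathsf r},\Pi_N\Big)\right)\Rightarrow(\mathcal P,\mathcal U,\mathcal G,\mathcal S).$$
*The four limits are independent. We have $\mathbb P(\mathcal P>y)=y^{-\kappa}$ for $y\ge1$, the density of $\mathcal U$ is proportional to $\omega$, $\mathcal G\sim\mathcal N(0,\sigma^2)$, and $\mathcal S\sim\mathsf S_{\gamma,d}$.*

*In particular, for $d=2$ the uniform measure on*
$$\Big\{\frac{y-\mathsf x}{\mathsf x'-\mathsf x}:y\in\mathcal H_N\Big\}\subset\mathbb C$$
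*converges in law to the area measure of the unit-area $\gamma$-Liouville quantum sphere with three marked points, embedded at $0,1,\infty$.*

**Theorem 1.4 (Maximum).** *Let $\alpha_*=bp+\sqrt{2d}\,(1-p)$. Conditionally on $\mathcal E_N$, and jointly with Theorem 1.3,*
$$\frac{\max_{D_N}h-\alpha_*n}{\sqrt{pn}}\Rightarrow\frac{\sqrt{2d}-\gamma}{\sqrt{2d}+\gamma}\,\mathcal G .$$

**Remark 1.5.** The conditioning changes the chaos parameter from $\alpha$ to $\gamma<\alpha$. It also removes all dependence of the shape on the domain and on the field. Every quantum sphere with $\gamma\in(0,2)$ arises in this way from the DGFF.

### 1.2. Related work and further questions

Theorems 1.1 and 1.4 and the limits $\mathcal P,\mathcal G$ have counterparts for BBM in [CM24], which builds on [CDM24]. We take from [CM24] the plan of comparing the level set with an exponential sum at parameter $\gamma$. Upper deviations for level sets of branching random walks are studied in [ZL24]. In the typical regime, level sets are compared with multiplicative chaos in [BL19] and [JLW22].

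For continuum chaos, Rhodes and Vargas [RV19] and Wong [W20] found the exact right tail of the total mass. In the plane, our $\mathsf T_{\gamma,2}$ equals their constant, which is $1-\gamma^2/4$ times the unit-volume Liouville reflection coefficient. Our change of measure is a two-point version of the one-point localization in [RV19]. Quantum spheres are obtained by conditioning continuum fields on large area in [DMS21] and [ArHS17], and [RV19] points out their role in the tail of the chaos.

These continuum results do not imply ours, for two reasons. Our threshold is a power of the lattice size, so the continuum limit cannot be taken first. Also, the ratio between the level set and the exponential sum stays random under the conditioning.

Our proofs use Gaussianity. The questions raised in [CM24] for local times of planar random walk and Brownian motion, and for the random model of the zeta function, are not settled here.

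### 1.3. Proof ideas

The cheapest way to produce $\mathcal E_N$ is to raise the field to height about $bpn$ on one ball of radius about $N^{1-p}$. The level $\alpha n$ is then reached inside that ball by ordinary $\gamma$-thick points. Without a tree, there is no first particle that marks this ball. We use two other devices.

First, we sample two points with weights $e^{\gamma h}$. They determine the position and the scale of the ball. An exact change of measure then produces a logarithmic singularity at each point and, as seen from the ball, a third one at infinity. The average of the field around the ball is Gaussian with large variance, so its law is locally flat. Integrating it out yields the Liouville field with three insertions. This is done in Section 3.

Second, we compare the level set with the exponential sum. The inequality $\mathbf 1_{h\ge\alpha n}\le e^{\gamma(h-\alpha n)}$ loses a factor $\sqrt n$, which must be recovered on an event of polynomially small probability. We do this by resampling the small-scale part of the field at a sampled point. The resampling spreads the height of that point over a window of width $\sqrt n$ and barely changes anything else. This is done in Section 4.

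### Notation convention

Constants $c,C$ and $O(1)$ terms may depend on the fixed parameters, including a compact set $K$, but never on $N$ or on lattice points. The notation $K\uparrow D$ refers to finite unions of closed cubes whose interiors increase to $D$. Finite measures carry the weak topology. We put $Q=d/\gamma+\gamma/2$ and $\psi(q)=(q-1)(\gamma^2q/2-d)$, and use
$$Q-\gamma=b-Q=\nu,\quad \alpha=\gamma+2\nu p,\quad \kappa-1=\frac{2\nu}\gamma=\frac{b\nu}d,\quad I=b\nu p,\quad \psi(\kappa+s)=\gamma\nu s+\frac{\gamma^2s^2}2 .$$

## 2. Preliminaries

### 2.1. Normalization and local averages

Define $z$ and $T$ by $z=\lambda_NN^{\gamma\nu p}=e^{\gamma\nu T}$. Then $T=pn+o(\sqrt n)$ and $z^{-\kappa}=\lambda_N^{-\kappa}N^{-I}$. We work with the measure
$$\mathbf P=z^\kappa\,\mathbb P$$
and write $\mathbf E$ for its integral. Define two random measures on $D_N$ by
$$\mathcal M(y)=\frac{e^{\gamma(h(y)-\alpha n)}}{\lambda_NN^a}=\frac{e^{\gamma h(y)}}{zN^{\gamma Q}},\qquad \mathcal L(y)=\frac{\sqrt n}{\lambda_NN^a}\mathbf 1_{\{h(y)\ge\alpha n\}} .$$
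Their total masses are $M$ and $L$, so that $\mathcal E_N=\{L\ge1\}$.

Extend $h$ by zero outside $D_N$, and set $h(w)=h(\lfloor w\rfloor)$ for $w\in\mathbb R^d$. Let $h_R(x)=\int h(x+Rw)\,\varrho(dw)$, so that $h_0=h$. Since $\varrho(B(w,\varepsilon))\le C\varepsilon$, integrating (A1) gives
$$\operatorname{Cov}(h_R(x),h_{R'}(x'))=\log\frac N{1\vee R\vee R'\vee|x-x'|}+O(1)\tag{2.1}$$
for $x\in K_N$, $x'\in D_N$ and $0\le R,R'\le CN$.

We often use the Cameron–Martin formula: biasing a Gaussian law by $e^\Lambda$, with $\Lambda$ linear in the field, adds $\operatorname{Cov}(\cdot,\Lambda)$ to the mean.

### 2.2. Multiplicative chaos

On any fixed ball, $-\log|w-w'|+L_0$ is a covariance once $L_0$ is large [W20, §2.2]. Let $\mathsf M$ be its chaos with parameter $\gamma$. We use three known facts.

**(F1)** The mass of a ball has finite moments of all orders $q<\kappa$, including negative ones. For $0<q<\kappa$ and $t \geq 0$, we have $\mathbb E\,\mathsf M(B(w,e^{-t}))^q\le Ce^{(\psi(q)-d)t}$. See [K85, RoV10].

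**(F2)** For open $A$, we have $w^\kappa\,\mathbb P(\mathsf M(A)>w)\to C|A|$ as $w\to\infty$, with $C$ independent of $A$ [W20, Theorem 1.1].

**(F3)** Let $Z$ be a piecewise continuous centered Gaussian field on $A$ whose covariance is bounded and at most $-\log|w-w'|+C$. If $L_0$ is large in terms of $C$, then for every convex $F\ge0$,
$$\mathbb EF\Big(\int_Ae^{\gamma Z-\gamma^2\operatorname{Var}Z/2}dw\Big)\le\mathbb EF(\mathsf M(A)).$$
This is Kahane's inequality [K85].

### 2.3. Useful estimates

The next three lemmas are proved in Appendix A.

**Lemma 2.1.** *Let $R\ge1$, and let $A\subset\mathbb Z^d$ have diameter at most $C_0R$. Let $Z$ be a Gaussian field on $A$ with covariance at most $\log(R/|y-y'|_+)+C_0$. Put $\Sigma=R^{-\gamma Q}\sum_{y\in A}e^{\gamma Z(y)}$.*

*(i) If $\mathbb EZ\le C_0$, then $\mathbb E\Sigma^q\le C$ for each $q\in(0,\kappa)$.*

*(ii) If $\mathbb EZ\ge-C_0$, $\operatorname{Var}Z\ge\log R-C_0$, and $A$ is a lattice cube with at least $R^d/C_0$ points, then $\mathbb E\Sigma^{-2}\le C$.*

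**Lemma 2.2.** *Assume (A1).*

*(i) For all $m>0$, we have $\mathbf P(M\ge m)\le Cm^{-\kappa}$, and hence $\mathbf E[M;M\ge m]\le Cm^{1-\kappa}$.*

*(ii) If $A$ is open and $A_N\subset D_N$ satisfies $A_N+[0,1)^d\subset NA$, then $\limsup_N\mathbf P(\mathcal M(A_N)\ge m)\le C|A|m^{-\kappa}$. In particular,*
$$\lim_{K\uparrow D}\limsup_N\mathbf P(\mathcal M(D_N\setminus K_N)\ge m)=0 .$$

*(iii) Let $\delta\in(0,1-p)$ and $\ell=N^{1-p-\delta}$. There is $\varepsilon_0>0$ such that, for large $N$,*
$$\sum_{y\in D_N}\mathbf E\big[\mathcal M(y);\ \mathcal M(B(y,\ell))\ge N^{-\varepsilon_0}\big]\le N^{-\varepsilon_0}.$$

**Lemma 2.3.** *Let $r_k\to\infty$. Let $Z_k$ be piecewise constant centered Gaussian fields on a ball, with covariances $-\log(|w-w'|\vee r_k^{-1})+O(1)$ that converge to $G_X$ uniformly away from the diagonal. Then $e^{\gamma Z_k-\gamma^2\operatorname{Var}Z_k/2}dw\Rightarrow\mathsf M_X$ on that ball.*

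## 3. The Optimal Strategy

This section describes the field when $M$ is of order one. Let $\mu=\mathcal M/M$. Extend $\mathbf P$ to a measure $\hat{\mathbf P}$ that also carries points $x,x',x'',x'''$, which given $h$ are independent samples from $\mu$. For a pair $(x,x')$, put
$$r=|x-x'|_+,\qquad t=\log\frac Nr,\qquad \tau=\frac{\nu(t-T)}{\sqrt{pn}},\qquad \theta=\frac{x'-x}r,\qquad \iota(y)=\frac{y-x}r .$$
Write $\iota_*$ for the push-forward by $\iota$, and $\mathfrak n$ for the standard Gaussian density.

**Proposition 3.1.** *Fix $m_0>0$. The law of $(M,\,x/N,\,\tau,\,(\theta,\iota_*\mu))$ under the restriction of $\hat{\mathbf P}$ to $\{M\ge m_0\}$ converges weakly to*
$$\mathsf T_{\gamma,d}\;\mathbf 1_{m\ge m_0}\,\kappa m^{-\kappa-1}dm\ \otimes\ \omega(u)\,du\ \otimes\ \mathfrak n(\tau)\,d\tau\ \otimes\ \mathsf S_{\gamma,d}.$$

### 3.1. Change of measure and proof of Proposition 3.1

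Fix $x,x'\in K_N$. Define
$$H=h_r(x),\qquad H_*=Qt+\nu T,\qquad \zeta=H-H_*,\qquad \mathcal Y(y)=r^{-\gamma Q}e^{\gamma(h(y)-H)},$$
and let $Y$ be the total mass of $\mathcal Y$. Then $M=e^{\gamma\zeta}Y$ and $\mu=\mathcal Y/Y$.

For real $q$, let $\mathbb P_q$ be $\mathbb P$ biased by $e^{\Lambda_q}$, where
$$\Lambda_q=\gamma h(x)+\gamma h(x')+\gamma(q-2)H .$$
Multiplying $\mu(x)\mu(x')$ by $1=e^{q\gamma\zeta}Y^qM^{-q}$ gives the exact identity
$$\mathbf E[\mu(x)\mu(x')F]=w_q\,\mathbb E_q\big[Y^{q-2}M^{-q}F\big],\qquad w_q=z^\kappa r^{-2\gamma Q}e^{-q\gamma H_*}\,\mathbb Ee^{\Lambda_q}.\tag{3.1}$$
By (2.1), $\frac12\operatorname{Var}\Lambda_q=\frac12q^2\gamma^2t+\gamma^2\log r+O(1)$. For bounded $s=q-\kappa$, this gives
$$w_q=(Nr)^{-d}\exp\Big(s\gamma\nu(t-T)+\frac{\gamma^2s^2}2t+O(1)\Big).\tag{3.2}$$

We write $\tilde{\mathbb P}=\mathbb P_\kappa$. Under $\tilde{\mathbb P}$, the variable $\zeta$ is Gaussian with mean $\sqrt{pn}\,\tau+O(1)$ and variance $t+O(1)$. We denote its density by $\mathfrak p$.

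Fix $\beta\in((\kappa-2)_+,\kappa-1)$. For $j\in\mathbb Z$, set
$$A_j=\{y\in D_N:\ e^{j-1}r<|y-x|_+\wedge|y-x'|_+\le e^jr\}.$$

**Lemma 3.2.** *There is $s_0>0$ such that, for $|q-\kappa|\le s_0$ and $x,x'\in K_N$,*
$$\mathbb E_q[\mathcal Y(A_j)^\beta]\le Ce^{-c|j|},\qquad \mathbb E_q[Y^\beta+Y^{-2}]\le C .$$

**Lemma 3.3.** *Let $x,x'\in K_N$, $|t-T|\le n^{2/3}$ and $|\zeta_0|\le n^{2/3}$. Then $\tilde{\mathbb E}[Y^\beta+Y^{-2}\mid\zeta=\zeta_0]\le C$.*

*Suppose also that $x/N\to u$ and that $\theta$ converges to a limit, again denoted by $\theta$. Then $(Nr)^dw_\kappa\to e^{e_0(u)}$, and under $\tilde{\mathbb P}(\cdot\mid\zeta=\zeta_0)$ we have $\iota_*\mathcal Y\Rightarrow e^{e_1(u)}\mathsf m_\theta$. The deterministic functions $e_0,e_1$ satisfy*
$$e^{e_0(u)+(\kappa-2)e_1(u)}=\omega(u)\,e^{\gamma^2(\kappa-2)(\kappa-3)U_0/2}.\tag{3.3}$$

*Proof of Proposition 3.1, given Lemmas 3.2 and 3.3.* The limit has no atom at $m_0$. It therefore suffices to treat a continuous test function $F$ with $|F|\le1$ that vanishes when $M\le m$, for some $m>0$.

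*Step 1: the boundary.* For every $\varepsilon>0$,
$$\hat{\mathbf P}(x\notin K_N,\ M\ge m)\le\mathbf P(\mathcal M(D_N\setminus K_N)\ge\varepsilon m)+\varepsilon\,\mathbf P(M\ge m).$$
By Lemma 2.2, we may restrict to $x,x'\in K_N$ and let $K\uparrow D$ at the end.

*Step 2: atypical distances.* Suppose that $|t-T|>n^{2/3}$. Use (3.1) with $s=-(\nu/\gamma)n^{-1/3}\operatorname{sign}(t-T)$. By (3.2) and Lemma 3.2,
$$\mathbf E[\mu(x)\mu(x');M\ge m]\le C(Nr)^{-d}e^{-cn^{1/3}} .$$
Since $\sum_{x,x'}(Nr)^{-d}\le Cn$, these pairs contribute $o(1)$.

*Step 3: domination.* For the remaining pairs, take $q=\kappa$. For small $\varepsilon>0$ we have $M^{-\kappa}|F|\le C(M^\varepsilon\wedge M^{-\varepsilon})$. Since $M=e^{\gamma\zeta}Y$, it follows that
$$Y^{\kappa-2}M^{-\kappa}|F|\le Ce^{-\varepsilon\gamma|\zeta|}V,\qquad V=Y^{\kappa-2+\varepsilon}+Y^{\kappa-2-\varepsilon}.\tag{3.4}$$
By the two lemmas, $V$ is bounded in $L^{1+\varepsilon}$ when $\varepsilon$ is small. This holds under $\tilde{\mathbb P}$, and under $\tilde{\mathbb P}(\cdot\mid\zeta=\zeta_0)$ for $|\zeta_0|\le n^{2/3}$. In particular, the event $|\zeta|>n^{2/3}$ contributes $O(ne^{-cn^{2/3}})$ after summation over pairs.

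Up to $o(1)$, the integral of $F$ is thus
$$\sum_{x,x'}\frac{w_\kappa}{\sqrt{pn}}\int_{|\zeta_0|\le n^{2/3}}\tilde{\mathbb E}\big[Y^{\kappa-2}M^{-\kappa}F\mid\zeta=\zeta_0\big]\,\sqrt{pn}\,\mathfrak p(\zeta_0)\,d\zeta_0 .\tag{3.5}$$
The Gaussian density satisfies $\sqrt{pn}\,\mathfrak p(\zeta_0)\le Ce^{-|\tau|+|\zeta_0|/\sqrt{pn}}$. By (3.4), the integrand is therefore at most $Ce^{-c|\zeta_0|-|\tau|}$.

*Step 4: the limit.* Let $(x/N,\tau,\theta)$ converge along a sequence of pairs. For fixed $\zeta_0$ we have $\sqrt{pn}\,\mathfrak p(\zeta_0)\to\mathfrak n(\tau)$. Apply Lemma 3.3 and uniform integrability, and substitute $m'=e^{\gamma\zeta_0+e_1(u)}|\mathsf m_\theta|$. The integral in (3.5) converges to
$$\frac{\mathfrak n(\tau)}\gamma\,e^{(\kappa-2)e_1(u)}\int_0^\infty\mathbb E\Big[|\mathsf m_\theta|^{\kappa-2}F\big(m',u,\tau,(\theta,\mathsf m_\theta/|\mathsf m_\theta|)\big)\Big]\frac{dm'}{m'^{\,\kappa+1}} .$$

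The measures $\sum_{x,x'}(Nr)^{-d}(pn)^{-1/2}\delta_{(x/N,\tau,\theta)}$ converge vaguely to $\nu^{-1}\mathbf 1_K\,du\,d\tau\,d\theta$, where $d\theta$ is surface measure. They give bounded mass to each unit interval of $\tau$. The bound of Step 3 therefore lets us pass to the limit in the sum. We conclude using (3.3) and $|S^{d-1}|/(\nu\gamma\kappa)=|B(0,1)|/(\kappa-1)$. ∎

The same bounds let us transfer estimates from $\tilde{\mathbb P}$ to $\hat{\mathbf P}$.

**Corollary 3.4.** *For all $m,\varepsilon>0$ there is $\rho>0$ with the following property. Suppose that events $E_{x,x'}$ satisfy, for all compact $K$ and all $J$,*
$$\limsup_N\ \sup_{x,x'\in K_N,\ |\tau|\le J,\ |\zeta_0|\le J}\tilde{\mathbb P}(E_{x,x'}\mid\zeta=\zeta_0)\le\rho .$$
*Then $\limsup_N\hat{\mathbf P}(E_{x,x'},\ M\ge m)\le\varepsilon$.*

*Proof.* By Steps 1–3, we can choose $K$ and $J$ so that the part outside the range of the supremum has measure at most $\varepsilon/2$ in the limit. By (3.4) and Hölder's inequality, the remaining part of (3.5) is at most $C\rho^c$ in the limit. ∎

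### 3.2. Proofs of the lemmas in Section 3.1

*Proof of Lemma 3.2.* Split $A_j$ into two parts according to which of $x,x'$ is nearer, breaking ties arbitrarily. Let $A$ be a nonempty part, $x_0$ its nearer point, and $R=e^jr\ge1$. Write
$$\mathcal Y(A)=e^{\gamma Qj+\gamma\Delta}\,\Sigma,\qquad \Delta=h_R(x_0)-H,\qquad \Sigma=R^{-\gamma Q}\sum_{y\in A}e^{\gamma(h(y)-h_R(x_0))}.$$
By (2.1),
$$\operatorname{Var}\Delta=|j|+O(1),\qquad \mathbb E_q\Delta=\begin{cases}\gamma|j|+O(1),&j\le0,\\-q\gamma j+O(1),&j>0.\end{cases}\tag{3.6}$$

By (2.1) and (A1), the field $h(y)-h_R(x_0)$ on $A$ has covariance at most $\log(R/|y-y'|_+)+C$. Its covariances with $\Lambda_q$ and with $\Delta$ are $O(1)$. Biasing $\mathbb P_q$ by $e^{\beta\gamma\Delta}$ and using Lemma 2.1(i), we get
$$\mathbb E_q[\mathcal Y(A)^\beta]\le Ce^{\beta\gamma Qj}\,\mathbb E_qe^{\beta\gamma\Delta}\le C\exp\Big(-\beta\gamma|j|\big(\nu-\gamma s_0-\tfrac{\beta\gamma}2\big)\Big).$$
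Since $\beta<2\nu/\gamma$, the bracket is positive for small $s_0$. Summing over $j$ bounds $\mathbb E_qY^\beta$, by Minkowski's inequality if $\beta\ge1$ and by subadditivity otherwise.

For the negative moment, take a lattice cube in $B(x,r)$ that contains $x$, has side comparable to $r$, and lies in $K'_N$ for a fixed compact $K'\subset D$. On this cube, $h(y)-H$ has covariance $\log(r/|y-y'|_+)+O(1)$, and its $\mathbb P_q$-mean is bounded below. Now apply Lemma 2.1(ii). ∎

*Proof of Lemma 3.3.* We first work under $\tilde{\mathbb P}$ without conditioning. Here $r\to\infty$ and $r/N\to0$. By (A2),
$$G_N(\lfloor x+rw\rfloor,\lfloor x+rw'\rfloor)=t+f(u)-\log|w-w'|+o(1),$$
locally uniformly for $w\ne w'$. By (A1), we may integrate this against $\varrho$.

It follows that $Z_N(w)=h(x+rw)-H$, once centered, satisfies the hypotheses of Lemma 2.3 on every ball. With $f=f(u)$ and $v=v(u)$, we also obtain
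$$\operatorname{Var}Z_N(w)=\log r+v-f+2U(w)-U_0+o(1),$$
$$\tilde{\mathbb E}Z_N(w)=-\gamma\log(|w||w-\theta|)+\gamma(U(0)+U(\theta))-\gamma(\kappa-2)(U(w)-U_0)+o(1),$$
locally uniformly away from $0$ and $\theta$. Similarly, $\frac12\operatorname{Var}\Lambda_\kappa=\frac12b^2t+\gamma^2\log r+e_0(u)+o(1)$, where
$$e_0=\tfrac{b^2}2f+\gamma^2(v-f)-\gamma^2(\kappa-2)(U(0)+U(\theta))-\tfrac{\gamma^2}2(\kappa-2)^2U_0 .$$
This gives the limit of $(Nr)^dw_\kappa$.

Lemma 2.3 now shows that $\iota_*\mathcal Y\Rightarrow e^{e_1(u)}\mathsf m_\theta$ vaguely on $\mathbb R^d\setminus\{0,\theta\}$, with
$$e_1=\tfrac{\gamma^2}2(v-f)+\gamma^2(U(0)+U(\theta))+\gamma^2(\kappa-\tfrac52)U_0 .$$
Identity (3.3) follows from these formulas. By Lemma 3.2, the mass of $\bigcup_{|j|>J}A_j$ tends to zero in probability as $J\to\infty$, uniformly in $N$. So the convergence holds in the weak topology. Fatou's lemma gives $\mathbb E[|\mathsf m_\theta|^\beta+|\mathsf m_\theta|^{-2}]<\infty$.

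We now add the conditioning. Put
$$g(y)=\frac{\operatorname{Cov}(h(y),H)}{\operatorname{Var}H},\qquad W(y)=e\vee\frac{|y-x|}r .$$
By (2.1), $|g(y)-1|\le Cn^{-1}\log W(y)$. The field $h^\circ=h+(\zeta_0-\zeta)g$ is independent of $\zeta$, and its law is $\tilde{\mathbb P}(\cdot\mid\zeta=\zeta_0)$. For large $C$, the event $E=\{|\zeta|\le Cn^{2/3}\}$ has probability tending to one, and on $E$,
$$\big|(h^\circ(y)-h^\circ_r(x))-(h(y)-H)\big|\le Cn^{-1/3}\log W(y)\qquad\text{for all }y\in D_N.\tag{3.7}$$

Let $\mathcal Y^\circ$ and $Y^\circ$ be built from $h^\circ$. By Lemma 3.2, the sum $Y_+=\sum_yW(y)^\varepsilon\mathcal Y(y)$ has a bounded moment of order $\beta$ for small $\varepsilon$. On $E$, (3.7) gives
$$c\,\mathcal Y(B(x,r))\le Y^\circ\le Y_+,\qquad \sum_y|\mathcal Y^\circ(y)-\mathcal Y(y)|\le Cn^{-1/3}Y_+ .$$
The second inequality shows that $\iota_*\mathcal Y^\circ$ has the same limit as $\iota_*\mathcal Y$. The first gives the moment bounds, because $E$ is independent of $h^\circ$ and the proof of Lemma 3.2 bounds $\tilde{\mathbb E}[\mathcal Y(B(x,r))^{-2}]$. ∎

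## 4. Sharp Estimate

### 4.1. Proofs of Theorems 1.1 and 1.3

Define
$$\Theta(\tau)=\frac1{\gamma\sqrt{2\pi(1-p)}}\exp\Big(-\frac{p\,\tau^2}{2(1-p)}\Big).$$
The first lemma shows that $L$ is rarely large when $M$ is small. The second identifies $\Theta(\tau)$ as the ratio of the two measures.

**Lemma 4.1.** *For every $\varepsilon>0$:*

*(i) $\lim_{K\uparrow D}\limsup_N\mathbf P(\mathcal L(D_N\setminus K_N)\ge\varepsilon)=0$.*

*(ii) $\lim_{m\downarrow0}\limsup_N\mathbf P(L\ge\varepsilon,\ M\le m)=0$.*

**Lemma 4.2.** *Let $\chi_{x,x'}:D_N\to[-1,1]$ be deterministic functions, which may depend on $N$. For all $m,\varepsilon>0$,*
$$\hat{\mathbf P}\big(|\mathcal L(\chi_{x,x'})-\Theta(\tau)\mathcal M(\chi_{x,x'})|>\varepsilon,\ M\ge m\big)\to0 .$$

*Proof of Theorems 1.1 and 1.3, given Lemmas 4.1 and 4.2.* Apply Lemma 4.2 to $\chi_{x,x'}=\chi\circ\iota$, with $\chi$ in a countable convergence-determining family that contains the constant $1$. Combine this with Proposition 3.1 and Lemma 4.1(ii). We find that the following two laws have the same weak limit:
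$$(L,\,x/N,\,\tau,\,(\theta,\iota_*\mathcal L/L))\ \text{ on }\{L\ge1\},\qquad (\Theta(\tau)M,\,x/N,\,\tau,\,(\theta,\iota_*\mu))\ \text{ on }\{\Theta(\tau)M\ge1\}.$$
After the substitution $y=\Theta(\tau)m$, this limit is
$$\mathsf T_{\gamma,d}\;\mathbf 1_{y\ge1}\,\kappa y^{-\kappa-1}dy\ \otimes\ \omega(u)\,du\ \otimes\ \Theta(\tau)^\kappa\,\mathfrak n(\tau)\,d\tau\ \otimes\ \mathsf S_{\gamma,d}.\tag{4.1}$$
The third factor is $\sigma(\gamma\sqrt{2\pi(1-p)})^{-\kappa}$ times the law $\mathcal N(0,\sigma^2)$. Taking total masses gives $\mathbf P(L\ge1)\to C_\star$, which is Theorem 1.1.

For Theorem 1.3 we must replace $(x,x')$ by the uniform points $(\mathsf x,\mathsf x')$ of $\mathcal H_N$. Append $(\iota(\mathsf x),\iota(\mathsf x'))$ to the first vector above, and $(\iota(x''),\iota(x'''))$ to the second. In both cases the new points are independent samples from the random measure in the vector, so the two limits still agree. The limiting measure has no atoms, so the two new points are distinct in the limit.

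Now recenter the measure at the first new point and rescale by the distance between the new points. This operation is continuous at almost every point of the limit. Passing to the new pair changes $x/N$ and $\tau$ by amounts that tend to zero in measure. The two recentered vectors therefore have the same limit.

Since $(h,x'',x''')$ has the same law as $(h,x,x')$, the recentered second vector has limit (4.1). Hence so does the first. Finally, $T=pn+o(\sqrt n)$ allows us to replace $T$ by $pn$. The identification with the quantum sphere is in Appendix B. ∎

### 4.2. Resampling at a sampled point

This subsection uses only (A1). Fix a compact $K$ and $\delta\in(0,(1-p)/2)$. Let $\ell=N^{1-p-\delta}$, and take $\varepsilon_0<1$ from Lemma 2.2(iii). For $y\in K_N$, put
$$\eta_y=h(y)-h_\ell(y),\qquad g_y(\cdot)=\frac{\operatorname{Cov}(h(\cdot),\eta_y)}{\operatorname{Var}\eta_y}.$$
By (2.1), $\operatorname{Var}\eta_y=\log\ell+O(1)$ and $g_y(y)=1+O(1/n)$. Also $g_y=O(1/n)$ outside $B(y,\ell)$, and the averages $(g_y)_\ell$ are $O(1/n)$ on all of $K_N$.

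Let $\mathbb P^y$ be $\mathbb P$ biased by $e^{\gamma h(y)}$. Then $\mathbb E^y\eta_y=\gamma\log\ell+O(1)$, and $\xi=\eta_y-\mathbb E^y\eta_y$ is independent of $h-\xi g_y$. Let $\xi'$ be an independent copy of $\xi$, and set
$$h'=h+(\xi'-\xi)g_y .$$
Let $\mathbf R$ be the measure on triples $(y,h,h')$ that gives $y\in K_N$ the weight $\mathbf E[\mathcal M(y)]$ and then samples $(h,h')$ in this way. It has four properties.

**(R1)** It is symmetric in $h$ and $h'$, and $\mathbf R[F(y,h)]=\mathbf E\sum_{y\in K_N}\mathcal M(y)F(y,h)$.

**(R2)** Given $(y,h')$, both $\xi$ and $h(y)$ are Gaussian with variance $\log\ell+O(1)$. The first is centered. The second has mean $h'_\ell(y)+\gamma\log\ell+O(1+|\xi'|/n)$.

**(R3)** We have $|h-h'|\le C|\xi-\xi'|/n$ outside $B(y,\ell)$, and $|h_\ell-h'_\ell|\le C|\xi-\xi'|/n$ on $K_N$.

**(R4)** Let $\mathcal B$ be the set where $|\xi|\vee|\xi'|>C_1n$, or where $\mathcal M(B(y,\ell))\ge N^{-\varepsilon_0}$ for $h$ or for $h'$. If $C_1$ is large, then $\mathbf R(\mathcal B)\le3N^{-\varepsilon_0}$.

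Property (R4) follows from Lemma 2.2(iii), (R1) and the Gaussian tail bound, since the total mass of $\mathbf R$ is at most a power of $N$.

For bounded integrable $\phi\ge0$, define a measure on $K_N$ by
$$\mathcal L_\phi(y)=\sqrt n\,\mathcal M(y)\,\phi(h(y)-\alpha n).$$
On $K_N$ we have $\mathcal L=\mathcal L_{\phi_0}$, where $\phi_0(u)=e^{-\gamma u}\mathbf 1_{u\ge0}$. We write $\mathcal L_*$ for the measure given by $\phi(u)=e^{-\gamma|u|}$. Thus $\mathcal L\le\mathcal L_*\le\sqrt n\,\mathcal M$ on $K_N$.

By (R3), outside $\mathcal B$ the resampling changes the $\mathcal M$-mass and the $\mathcal L_*$-mass of any set by at most a bounded factor and an additive error $\sqrt nN^{-\varepsilon_0}$.

Let $A_N\subset K_N$, and let $E,E'$ be sets of fields such that, outside $\mathcal B$, $h\in E$ implies $h'\in E'$. By (R1) and (R4),
$$\mathbf E[\mathcal L_\phi(A_N);E]\le\mathbf R\big[\sqrt n\,\phi(h(y)-\alpha n);\ y\in A_N,\ h'\in E'\big]+3\|\phi\|_\infty\sqrt nN^{-\varepsilon_0}.$$
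Given $(y,h')$, the density of $h(y)$ is at most $C/\sqrt n$, by (R2). Using (R1) again, we obtain
$$\mathbf E[\mathcal L_\phi(A_N);E]\le C\|\phi\|_1\,\mathbf E[\mathcal M(A_N);E']+3\|\phi\|_\infty\sqrt nN^{-\varepsilon_0}.\tag{4.2}$$

### 4.3. Proofs of the lemmas in Section 4.1

*Proof of Lemma 4.1.* We first show, using only (A1), that for $A_N\subset K_N$ and $m\in(0,1)$,
$$\limsup_N\mathbf P(\mathcal L_*(A_N)\ge\varepsilon,\ \mathcal M(A_N)\le m)\le C_{K,\varepsilon}\,m .\tag{4.3}$$
On this event, $\mathcal M(A_N)\ge\varepsilon/\sqrt n$. Let $m'=2^{-j}m\ge\varepsilon/\sqrt n$ with $j\ge0$, and let $k=\lceil\kappa\rceil+1$. For $0\le i\le k$, set
$$E_i=\big\{\mathcal L_*(A_N)\ge\varepsilon C_2^{-i},\quad C_2^{-i}m'/2\le\mathcal M(A_N)\le C_2^im'\big\}.$$
If $C_2$ and $N$ are large, then outside $\mathcal B$, $h\in E_i$ implies $h'\in E_{i+1}$. Markov's inequality and (4.2) give
$$\mathbf P(E_i)\le Cm'\,\mathbf P(E_{i+1})+C\sqrt nN^{-\varepsilon_0}.$$
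By Lemma 2.2(i), $\mathbf P(E_k)\le Cm'^{-\kappa}$. Iterating $k$ times yields $\mathbf P(E_0)\le Cm'+C\sqrt nN^{-\varepsilon_0}$. Summing over the $O(\log n)$ values of $m'$ proves (4.3).

For (i), let $A_N=D_N\setminus K_N$, and use a superscript $+$ for objects built from the field $h^+$ of (A3). Each point of $\mathcal H_N$ lies in the level set of $h+\Phi$ or in that of $h-\Phi$, and these two fields have the same law. Hence
$$\mathbf P(\mathcal L(A_N)\ge\varepsilon)\le2\,\mathbf P(\mathcal L^+(A_N)\ge\varepsilon/2).$$
Apply (4.3) to $h^+$, with the fixed compact set $\overline D\subset D^+$. The limit superior of the right side is at most
$$C_\varepsilon m+2\limsup_N\mathbf P(\mathcal M^+(A_N)\ge m),$$
where $C_\varepsilon$ does not depend on $K$. Let $K\uparrow D$, using Lemma 2.2(ii) for $h^+$, and then let $m\downarrow0$. This proves (i). Assertion (ii) follows from (i) and from (4.3) with $A_N=K_N$. ∎

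*Proof of Lemma 4.2.* We begin with three reductions, each of which costs an arbitrarily small amount of measure in the limit.

First, by Lemmas 2.2(ii) and 4.1(i), we may assume that every $\chi_{x,x'}$ vanishes outside $K_N$. Next, apply (4.2) with $E=\{M\ge m\}$ and $E'=\{M\ge m/C\}$, for one fixed value of $\delta$. With Lemma 2.2(i), this gives
$$\limsup_N\mathbf E[\mathcal L_\phi(K_N);M\ge m]\le C_{K,m}\|\phi\|_1 .$$
So we may replace $\mathcal L$ by $\mathcal L_\phi$, where $\phi\ge0$ is Lipschitz, compactly supported, close to $\phi_0$ in $L^1$, and has integral $1/\gamma$. Finally, by the same bound and Lemma 2.2(i), we may restrict to the event $\{M\le J,\ \mathcal L_*(K_N)\le J\}$ for a large $J$.

We now fix $K,\phi,J$, and will send $\delta$ to zero last. For $y\in K_N$, put
$$k(y)=\frac{\sqrt n}{\gamma\sqrt{2\pi\log\ell}}\exp\Big(-\frac{(h_\ell(y)+\gamma\log\ell-\alpha n)^2}{2\log\ell}\Big),\qquad \bar{\mathcal L}(y)=k(y)\mathcal M(y).$$
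The function $k$ is bounded, uniformly in $\delta$, and is Lipschitz in $h_\ell(y)$.

*Step 1: $\mathcal L_\phi$ is close to $\bar{\mathcal L}$.* Let $\mathcal D=\mathcal L_\phi-\bar{\mathcal L}$ and $S(u)=(-1)\vee(u\wedge1)$. Let $\Omega\in[0,1]$ be a Lipschitz function of $(M,\mathcal L_*(K_N))$ that equals $1$ on $[m,J]\times[0,J]$ and vanishes outside $[m/2,2J]\times[0,2J]$. Define
$$F_y(h)=\Omega\sum_{x,x'}\mu(x)\mu(x')\,\chi_{x,x'}(y)\,S\big(\mathcal D(\chi_{x,x'})\big).$$
Then $|F_y|\le1$, and $F_y$ is a Lipschitz function of $(\mathcal M,\mathcal L_*,\mathcal D)$ for the total variation norm, uniformly in $y$ and $N$. Since $uS(u)\ge u^2\wedge1$,
$$\hat{\mathbf E}\big[\Omega\cdot(\mathcal D(\chi_{x,x'})^2\wedge1)\big]\le\mathbf E\sum_{y}\mathcal D(y)F_y(h).\tag{4.4}$$
We show that the right side tends to zero.

Let $\mathcal B'$ be the union of $\mathcal B$ and the set where both $|\xi|\vee|\xi'|>n^{2/3}$ and $M(h)\vee M(h')\ge m/2$. On $\mathcal B'\setminus\mathcal B$, both $M(h)$ and $M(h')$ are at least $m/C$. By (R1), (R2), (R4) and Lemma 2.2(i),
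$$\mathbf R(\mathcal B')\le3N^{-\varepsilon_0}+Ce^{-cn^{1/3}}\,\mathbf E[M;M\ge m/C]=o(n^{-1/2}).$$

Suppose that we are outside $\mathcal B'$ and that $\Omega(h)$ or $\Omega(h')$ is nonzero. By (R3), the field changes by $O(n^{-1/3})$ outside $B(y,\ell)$, and $h_\ell$ changes by $O(n^{-1/3})$ on $K_N$. For $|\Delta|\le1$ we have
$$|e^{\gamma\Delta}\phi(u+\Delta)-\phi(u)|\le C|\Delta|e^{-\gamma|u|}.$$
The ball $B(y,\ell)$ carries mass at most $C\sqrt nN^{-\varepsilon_0}$ under each of our measures. So $\mathcal M$, $\mathcal L_*$ and $\mathcal D$ all change by $O(n^{-1/3})$ in total variation. We conclude that, outside $\mathcal B'$,
$$|F_y(h)-F_y(h')|\le Cn^{-1/3}\,\mathbf 1_{\{M(h')\ge m/4\}}.\tag{4.5}$$

By (R2), the conditional mean of $\sqrt n\,\phi(h(y)-\alpha n)$ given $(y,h')$ is bounded. When $|\xi'|\le C_1n$, it equals $k(y;h')+O(n^{-1/2})$, where $k(y;h')$ is $k(y)$ computed from $h'$. Moreover $\mathbf R(M(h')\ge m/4)\le C$. Using (R1) and (4.5), we obtain
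$$\begin{aligned}\mathbf E\sum_y\mathcal L_\phi(y)F_y(h)&=\mathbf R\big[\sqrt n\,\phi(h(y)-\alpha n)F_y(h)\big]\\&=\mathbf R\big[\sqrt n\,\phi(h(y)-\alpha n)F_y(h')\big]+o(1)\\&=\mathbf R\big[k(y;h')F_y(h')\big]+o(1)\\&=\mathbf E\sum_y\bar{\mathcal L}(y)F_y(h)+o(1).\end{aligned}$$
Thus (4.4) tends to zero for each fixed $\delta$.

*Step 2: $\bar{\mathcal L}$ is close to $\Theta(\tau)\mathcal M$.* Since we have restricted to $M\le J$, it suffices to prove that
$$\lim_{\delta\downarrow0}\limsup_N\hat{\mathbf E}\big[|k(x'')-\Theta(\tau)|;\ x''\in K_N,\ M\ge m\big]=0 .\tag{4.6}$$
By Proposition 3.1, on $\{M\ge m\}$ the ratio $|x''-x|/r$ converges in law to a finite nonzero limit. So the values of $\tau$ for the pairs $(x,x')$ and $(x'',x)$ differ by $o(1)$ in measure. By exchangeability, we may therefore replace $x''$ by $x$ in (4.6).

Put $\Delta=h_\ell(x)-H-\gamma\log(r/\ell)$. Using $\alpha=\gamma+2\nu p$, we find
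$$h_\ell(x)+\gamma\log\ell-\alpha n=\Delta+\zeta+\sqrt{pn}\,\tau+2\nu(T-pn).$$
Since $\log\ell=(1-p-\delta)n$, it follows that
$$|k(x)-\Theta(\tau)|\le C\Big(\delta+\frac{|\Delta|+|\zeta|}{\sqrt n}\Big)+o(1).$$
Let $\tau$ and $\zeta_0$ be bounded. By (2.1), under $\tilde{\mathbb P}(\cdot\mid\zeta=\zeta_0)$ the variable $\Delta$ has mean $O(1)$ and variance at most $\delta n+o(n)$. The event $\{|\Delta|+|\zeta|>\delta^{1/4}\sqrt n\}$ therefore has conditional probability at most $2\sqrt\delta$ for large $N$. Corollary 3.4 now gives (4.6). ∎

### 4.4. Proof of Theorem 1.4

Write $\gamma_c=\sqrt{2d}$, so that $\gamma<\gamma_c<b$. We first work under $\tilde{\mathbb P}$, with $x,x'\in K_N$ and bounded $\tau$.

Let $A$, $x_0$, $R=e^jr$ and $\Delta$ be as in the proof of Lemma 3.2. The set $A$ has $O(R^d)$ points, and $\tilde{\mathbb E}e^{\gamma_c(h(y)-h_R(x_0))}\le CR^d$ for $y\in A$. Hence
$$\tilde{\mathbb P}\Big(\max_A(h-h_R(x_0))\ge\gamma_c\log R+u\Big)\le Ce^{-\gamma_cu}.$$
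By (3.6), $\Delta+\gamma_cj$ has variance $|j|+O(1)$ and mean at most $-c_1|j|+O(1)$, where $c_1=(\gamma_c-\gamma)\wedge(b-\gamma_c)$. Take $u=u_0+c_1|j|/4$ and sum over $j$. This shows that
$$\max_{y\in D_N}\Big(h(y)-H+\frac{c_1}4\log W(y)\Big)-\gamma_c\log r$$
is bounded above in probability.

For the lower bound we use [DRZ17, Theorem 1.2]. It implies that a centered Gaussian field on a lattice cube of side $R$, with covariance $\log(R/|y-y'|_+)+O(1)$, has maximum $\gamma_c\log R-\frac3{2\gamma_c}\log\log R$ up to a tight error. Apply this to $h-H$ on a cube in $B(x,r)$ with side comparable to $r$, where the $\tilde{\mathbb P}$-mean of $h-H$ is bounded below. With probability tending to one,
$$\max_{B(x,r)}(h-H)\ge\gamma_c\log r-n^{1/4}.$$

By (3.7), both bounds persist under $\tilde{\mathbb P}(\cdot\mid\zeta=\zeta_0)$ for bounded $\zeta_0$. Corollary 3.4 and Lemma 4.1(ii) then show that, in measure on $\mathcal E_N$,
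$$\max_{D_N}h=H_*+\gamma_c\log r+o(\sqrt n)=\alpha_*n+\frac{Q-\gamma_c}\nu\sqrt{pn}\,\tau+o(\sqrt n).$$
We have $(Q-\gamma_c)/\nu=(\gamma_c-\gamma)/(\gamma_c+\gamma)$. By Section 4.1, $\tau$ differs by $o(1)$ in measure from the third coordinate in Theorem 1.3. This proves the theorem. ∎

## Appendix A. Proofs of the lemmas in Section 2

### A.1. Proof of Lemma 2.1

Let $\Sigma'=R^{-d}\sum_Ae^{\gamma(Z-\mathbb EZ)-\gamma^2\operatorname{Var}Z/2}$. Write this sum as an integral over unit cubes and rescale by $R$. The rescaled covariance is at most $-\log|w-w'|+C$, so (F3) applies.

In case (i) we have $\Sigma\le C\Sigma'$. Use the convex function $F(m)=m^{q\vee1}$, then (F1), and Jensen's inequality if $q<1$. In case (ii) we have $\Sigma\ge c\Sigma'$, and the rescaled cube contains a ball of fixed radius. Use $F(m)=m^{-2}$ and (F1). ∎

### A.2. Proof of Lemma 2.2

By (A1), $z\mathcal M(A_N)\le C\Sigma'$, where $\Sigma'=N^{-d}\sum_{A_N}e^{\gamma h-\gamma^2\operatorname{Var}h/2}$. By (F3),
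$$\mathbb P(\Sigma'\ge2w)\le w^{-1}\,\mathbb E(\Sigma'-w)_+\le w^{-1}\,\mathbb E(\mathsf M(A)-w)_+ .$$
Since $\kappa>1$, (F2) shows that the right side is at most $C_Aw^{-\kappa}$ for all $w>0$, and is asymptotic to $C|A|w^{-\kappa}$ as $w\to\infty$. As $z\to\infty$, this gives (i) and the first part of (ii). For the second part, take $A$ to be a small neighborhood of $\overline D\setminus\operatorname{int}K$.

For (iii), let $t=(p+\delta)n$. Choose $O(e^{dt})$ balls $B$ of radius $2\ell$ such that each $B(y,\ell)$ lies in one of them. For $q=\kappa+s\in(1,\kappa)$, facts (F3) and (F1) bound the sum in (iii) by
$$N^{\varepsilon_0(q-1)}\sum_B\mathbf E[\mathcal M(B)^q]\le CN^{\varepsilon_0(q-1)}z^{-s}e^{\psi(q)t}=CN^{\varepsilon_0(q-1)}e^{s\gamma\nu(t-T)+\gamma^2s^2t/2}.$$
Here $t-T=\delta n+o(n)$. Choose $s<0$ close to zero, and then $\varepsilon_0$ small. ∎

### A.3. Proof of Lemma 2.3

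We use a standard interpolation argument, as in [RoV10, JS17]. Let $\tilde Z_k$ be $X$ mollified at scale $1/r_k$, taken independent of $Z_k$. Its normalized exponential converges to $\mathsf M_X$. The difference $\mathsf d_k$ of the two covariances is uniformly bounded and tends to zero uniformly away from the diagonal.

Let $\mathsf M_s$ be the normalized exponential of $\sqrt sZ_k+\sqrt{1-s}\,\tilde Z_k$. For continuous $\chi$ with values in $[0,1]$, Kahane's interpolation formula gives
$$\frac d{ds}\mathbb Ee^{-\mathsf M_s(\chi)}=\frac{\gamma^2}2\,\mathbb E\Big[e^{-\mathsf M_s(\chi)}\iint\mathsf d_k(w,w')\chi(w)\chi(w')\,\mathsf M_s(dw)\mathsf M_s(dw')\Big].$$
For fixed $\varepsilon$, the region $|w-w'|>\varepsilon$ contributes $o(1)$, because $m^2e^{-m}$ is bounded. The rest contributes at most $C\,\mathbb E\max_B\mathsf M_s(B)$, where $B$ ranges over $O(\varepsilon^{-d})$ balls of radius $2\varepsilon$.

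Fix $q\in(1,\kappa)$. By (F3) and (F1),
$$\mathbb E\max_B\mathsf M_s(B)\le\Big(\sum_B\mathbb E\,\mathsf M_s(B)^q\Big)^{1/q}\le C\varepsilon^{-\psi(q)/q}.$$
This tends to zero with $\varepsilon$, since $\psi(q)<0$. So the Laplace functionals of the two sequences have the same limit. ∎

## Appendix B. The planar case

### B.1. The DGFF satisfies the assumptions

Let $\mathfrak a$ be $\pi/2$ times the potential kernel of simple random walk. Then $\mathfrak a(0)=0$ and $\mathfrak a(x)=\log|x|+\gamma_E+\frac32\log2+O(|x|^{-2})$. If $S_{\rm exit}$ is the exit position of the walk from $D_N$, then
$$G_N(x,y)=\mathbb E_x[\mathfrak a(S_{\rm exit}-y)]-\mathfrak a(x-y).$$
When $x/N\to u\in D$, the law of $S_{\rm exit}/N$ converges to harmonic measure from $u$. See [B20, Lecture 1] for these facts.

Together with $G_N\ge0$, they give (A1) and (A2), with
$$f=\log\operatorname{CR}(\cdot,D),\qquad v=f+\gamma_E+\tfrac32\log2 .$$
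Hence $\omega=8e^{2\gamma_E}\operatorname{CR}(\cdot,D)^{2\kappa}$. Assumption (A3) is the Gibbs–Markov decomposition of the DGFF in a larger square.

### B.2. The quantum sphere and the constant

For $d=2$ we have $U(w)=\log|w|_+$ and $U_0=0$. Thus $X$ is the whole-plane free field with zero average on the unit circle. Its law is rotation invariant, so rotating $\theta$ to $1$ turns $\mathsf m_\theta$ into
$$\mathsf m_1(dw)=\frac{|w|_+^{3\gamma^2-4}}{|w|^{\gamma^2}|w-1|^{\gamma^2}}\,\mathsf M_X(dw).$$
The law of $\mathsf m_1/|\mathsf m_1|$, biased by $|\mathsf m_1|^{\kappa-2}$, is the unit-volume Liouville measure with three $\gamma$-insertions at $0,1,\infty$, as constructed in [DKRV16] and [KRV20, §2]. By the main theorem of [ArHS17], this is the area measure of the three-pointed unit-area quantum sphere of [DMS21]. This completes the proof of Theorem 1.3.

Put $l(x)=\Gamma(x)/\Gamma(1-x)$ and $\Upsilon=\Upsilon_{\gamma/2}$. We apply the DOZZ formula, which is the main theorem of [KRV20], with all three weights equal to $\gamma$. Its hypotheses hold because $\gamma<Q$ and $\kappa-2<\kappa-1=2(Q-\gamma)/\gamma$. It gives
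$$\frac2\gamma\,\Gamma(2-\kappa)\,\mathbb E|\mathsf m_1|^{\kappa-2}=\Big(\pi\,l(1/\kappa)\,(\gamma/2)^{2-\gamma^2/2}\Big)^{\kappa-2}\frac{\Upsilon'(0)\,\Upsilon(\gamma)^3}{\Upsilon(\gamma-2/\gamma)\,\Upsilon(\gamma/2)^3}.$$
For integer $\kappa$, this is read after division by $\Gamma(2-\kappa)$, using continuity in the weights.

The shift relations for $\Upsilon$ give $\Upsilon'(0)=\Upsilon(\gamma/2)$ and
$$\Upsilon(\gamma)=l(1/\kappa)\,(\gamma/2)^{1-\gamma^2/2}\,\Upsilon(\gamma/2)=l(2-\kappa)\,(\gamma/2)^{3-2\kappa}\,\Upsilon(\gamma-2/\gamma).$$
Substituting these, we obtain
$$\mathbb E|\mathsf m_1|^{\kappa-2}=\frac{\pi^{\kappa-2}\,l(1/\kappa)^\kappa}{\Gamma(\kappa-1)},\qquad \mathsf T_{\gamma,2}=\frac{\pi^{\kappa-1}\,l(1/\kappa)^\kappa}{\Gamma(\kappa)} .$$
Corollary 1.2 now follows from Theorem 1.1 with $\lambda_N=\sqrt n$. ∎

## References

[AHS19] E. Aïdékon, Y. Hu, Z. Shi. Large deviations for level sets of branching Brownian motion and Gaussian free fields. *J. Math. Sci.* 238 (2019), 348–365.

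[ArHS17] J. Aru, Y. Huang, X. Sun. Two perspectives of the 2D unit area quantum sphere and their equivalence. *Comm. Math. Phys.* 356 (2017).

[B20] M. Biskup. Extrema of the two-dimensional discrete Gaussian free field. In *Random Graphs, Phase Transitions, and the Gaussian Free Field*, Springer, 2020.

[BL19] M. Biskup, O. Louidor. On intermediate level sets of two-dimensional discrete Gaussian free field. *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).

[CDM24] X. Chen, L. de Raphélis, H. Ma. Branching random walk conditioned on large martingale limit. arXiv:2408.05538.

[CM24] X. Chen, H. Ma. Branching Brownian motion conditioned on large level sets. arXiv:2409.16104.

[D06] O. Daviaud. Extremes of the discrete two-dimensional Gaussian free field. *Ann. Probab.* 34 (2006).

[DKRV16] F. David, A. Kupiainen, R. Rhodes, V. Vargas. Liouville quantum gravity on the Riemann sphere. *Comm. Math. Phys.* 342 (2016).

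[DMS21] B. Duplantier, J. Miller, S. Sheffield. Liouville quantum gravity as a mating of trees. *Astérisque* 427 (2021).

[DRZ17] J. Ding, R. Roy, O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. *Ann. Probab.* 45 (2017). arXiv:1503.04588.

[JLW22] J. Junnila, G. Lambert, C. Webb. Multiplicative chaos measures from thick points of log-correlated fields. arXiv:2209.06548.

[JS17] J. Junnila, E. Saksman. Uniqueness of critical Gaussian chaos. *Electron. J. Probab.* 22 (2017).

[K85] J.-P. Kahane. Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9 (1985).

[KRV20] A. Kupiainen, R. Rhodes, V. Vargas. Integrability of Liouville theory: proof of the DOZZ formula. *Ann. of Math.* 191 (2020). arXiv:1707.08785.

[RoV10] R. Robert, V. Vargas. Gaussian multiplicative chaos revisited. *Ann. Probab.* 38 (2010).

[RV19] R. Rhodes, V. Vargas. The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient. *Ann. Probab.* 47 (2019).

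[W20] M. D. Wong. Universal tail profile of Gaussian multiplicative chaos. *Probab. Theory Related Fields* 177 (2020). arXiv:1902.04054.

[ZL24] S. Zhang, L. Luo. Upper deviation probabilities for level sets of a supercritical branching random walk. arXiv:2402.03872.
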